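\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Vect}{\operatorname{Vec}}

\begin{document}
\title[Nichols algebras of objects of prime dimension]{Finite Nichols algebras of objects of odd prime dimension in weakly group-theoretical categories}
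\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16T05, 18M20, 20F36}
\keywords{Nichols algebra, fusion category, de-equivariantization, Weil representation}

\begin{abstract}
We classify the simple objects of odd prime dimension in weakly group-theoretical braided fusion categories whose Nichols algebras are finite. This extends a theorem of Heckenberger, Meir and Vendramin from group algebras to all weakly group-theoretical semisimple quasi-Hopf algebras. Seven examples appear which do not come from groups, with or without a $3$-cocycle. Their dimensions are $36$, $48$ and $6480$, and those of dimension $36$ live over a semisimple Hopf algebra.
\end{abstract}
\maketitle

\section{Introduction}

Nichols algebras are the basic pieces from which non-semisimple Hopf algebras and finite tensor categories are built on top of semisimple ones. To classify Hopf algebras whose coradical is a Hopf subalgebra, one must first decide which Yetter--Drinfeld modules over a semisimple Hopf algebra have a finite dimensional Nichols algebra, see \cite{A,AGM}. Root systems are a powerful tool for direct sums of simple modules. They say nothing about a single simple module.

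Over groups, the first classification for simple modules was obtained by Heckenberger, Meir and Vendramin \cite{HMV}, who settled the case of prime dimension by reduction to positive characteristic. Andruskiewitsch, Heckenberger and Vendramin \cite{AHV} then treated solvable groups. Beyond ordinary groups, Li classified pairs of simple modules over non-abelian groups with a $3$-cocycle \cite{Li1}, and showed that in several families of fusion categories a finite Nichols algebra must be generated by a simple object \cite{Li2}. To our knowledge, the problem for simple modules of prime dimension has remained open over semisimple Hopf algebras that are not group-theoretical, such as those of Nikshych \cite{Ni}.

The aim of this paper is to solve this problem, for odd primes, in every weakly group-theoretical braided fusion category in the sense of \cite{ENO1}. This class contains the Yetter--Drinfeld categories of all semisimple quasi-Hopf algebras known to us. Besides diagonal type and the five examples of \cite{HMV}, exactly seven examples occur. Their Hilbert series are
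\[
(2)_s(3)_s(6)_s,\qquad (3)_s(4)_s^2,\qquad (5)_s(6)_s^4,
\]
where $(n)_s=1+s+\dots+s^{n-1}$. We have not found them in the literature.

Our starting point is the method by which Huang, Liu and Ye \cite{HLY}, building on work of Etingof and Gelaki, classified tame graded elementary quasi-Hopf algebras. They carry a finiteness property along equivariantization and de-equivariantization, and they enlarge a group until a $3$-cocycle becomes a coboundary. We apply these two steps to the finiteness of a Nichols algebra. They reduce the problem to \cite{HMV}, except for a cocycle on a dihedral group and one family of objects attached to unitary groups over $\F_{p^2}$.

This family presents two difficulties. The first is that it has no underlying group algebra to reduce modulo $p$. We reduce the algebras containing its braid group representations instead, using an order whose special fibre is a restricted Weyl algebra. The arguments of \cite{HMV,AHV} can then be adapted, and leave seven candidates. The second difficulty is that reduction only bounds a Nichols algebra from below. Here the key observation is that the relations in characteristic $p$ stop in degree $4$ or $6$, exactly where the relevant Deligne--Mostow uniformization becomes Euclidean. By a theorem of Kapranov and Schechtman, the Hilbert series up to that degree is then given by character sums over complex reflection groups. No computer calculation is used.

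Section 2 collects preliminaries. In Section 3 we determine the braidings of simple objects of odd prime dimension. The unitary objects are constructed in Section 4 and reduced modulo $p$ in Section 5. Section 6 computes the new Nichols algebras, and the classification is stated in Section 7.

Fusion categories are over $\C$, and $\dim$ is the Frobenius--Perron dimension. Throughout, $p$ is an odd prime, $\F=\F_{p^2}\subset\kk=\overline{\F}_p$, $\bar a=a^p$ and $\Tr a=a+\bar a$. We put $\zeta=e^{2\pi i/p}$ and $\psi(j)=\zeta^j$ for $j\in\F_p$.

\section{Preliminaries}

In this section we recall what is needed about Nichols algebras, de-equivariantization and root systems. Our general reference is \cite{HS}.

\subsection{Nichols algebras}
The braid group $B_n=\langle\sigma_1,\dots,\sigma_{n-1}\rangle$ acts on $V^{\otimes n}$. The Nichols algebra $\B(V)$ is the sum of the images of the quantum symmetrizers $S_n\in\Z B_n$. Its Hilbert series is $H_V(s)=\sum\dim\B(V)_n\,s^n$, and $\B(V)$ is \emph{finite} if this is a polynomial. We call $V$ and $V'$ \emph{equivalent} if the images of each $f\in\C B_n$ in $V^{\otimes n}$ and $V'^{\otimes n}$ have the same dimension, for all $n$. Then $H_V=H_{V'}$.

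A \emph{pre-Nichols algebra} of $L$ is a connected graded Hopf algebra $R$ generated by $R_1=L$. It maps onto $\B(L)$, and it is free over any graded Hopf subalgebra. The kernel of $R_2\to\B(L)_2$ is primitive. If $R$ is finite and $W$ is a composition factor of this kernel, then $\B(L\oplus W)$ is finite. This follows by filtering $R$ by powers of its primitive part, as in \cite{HMV}.

For $1\ne t\in\F_p^\times$, let $\Aff(p,t)$ be the rack $\F_p$ with $i\triangleright j=(1-t)i+tj$.

\begin{theorem}[\cite{HMV}]\label{hmv}
A complex Yetter--Drinfeld module of dimension $p$ with support $\Aff(p,t)$ has a finite Nichols algebra if and only if its braiding is given by the constant cocycle $-1$ and
\[(p,t)\in\{(3,2),(5,2),(5,3),(7,3),(7,5)\}.\]
\end{theorem}

\subsection{De-equivariantization}
Let $\Rep G$ be a Tannakian subcategory of a braided fusion category $\mathcal C$. The de-equivariantization $\mathcal C_G$ is a braided $G$-crossed category whose equivariantization is $\mathcal C$, see \cite{DGNO}. The functor $F:\mathcal C\to\mathcal C_G$ is \emph{central}: each $F(V)$ has a half-braiding
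\[c_Y:F(V)\otimes Y\longrightarrow Y\otimes F(V),\qquad Y\in\mathcal C_G,\]
extending the braiding of $\mathcal C$. Since $F$ is exact and preserves dimensions, $F(V)$ with this half-braiding is equivalent to $V$. If $V$ is simple, the simple summands of $F(V)$ form one $G$-orbit and have equal multiplicities.

\begin{lemma}[\cite{DGNO,Na}]\label{core}
Let $\mathcal C$ be integral and weakly group-theoretical, and let $\Rep G$ be a maximal Tannakian subcategory. Then $\mathcal C_G$ is integral. Its neutral component is pointed and has no nontrivial $G$-stable Tannakian subcategory.
\end{lemma}

\subsection{Diagonal type in characteristic $p$}
A finite Nichols algebra of diagonal type over $\kk$, with bicharacter $\mathbf q$, has a finite root system. We call $\mathbf q(\alpha,\alpha)$ the \emph{label} of $\alpha$, and write diagrams of rank two as $(q_{11},q_{12}q_{21},q_{22})$. We use the following facts \cite{HS,HY,CH}.
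\begin{itemize}
\item[(D1)] Roots are indivisible, and there is a PBW basis with one generator $x_\alpha$ for each positive root. Its height $N_\alpha$ is the order of the label, or $p$ if the label is $1$.
\item[(D2)] For a convex order, $x_\alpha^{N_\alpha}=0$, and the braided commutator of $x_\alpha$ and $x_\beta$ is a combination of ordered monomials in the root vectors between them. These relations reduce every word to the PBW basis.
\item[(D3)] Let $\alpha\neq\beta$ be positive roots such that all positive roots in their span lie in $\mathbb N_0\alpha+\mathbb N_0\beta$. Then the restriction of $\mathbf q$ to $\alpha,\beta$ has a finite Nichols algebra.
\end{itemize}

\section{Simple objects of prime dimension}

In this section we show that only three kinds of braidings occur. The representations below are Gaussian braid group representations, of the kind studied in \cite{GJ,GKRZ}.

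Let $A$ be an abelian group of order $p^2$ with a nondegenerate bicharacter $\beta$. Let $E_n$ be the algebra generated by invertible elements $u_i(a)$, for $1\le i<n$ and $a\in A$, where generators with $|i-j|>1$ commute and
\begin{equation}\label{rel}
u_i(a)u_i(a')=\beta(a,a')u_i(a+a'),\qquad
u_i(a)u_{i+1}(a')=\beta(a',a)u_{i+1}(a')u_i(a).
\end{equation}
It is a twisted group algebra of $A^{n-1}$.

\begin{definition}
An object $V$ is \emph{Gaussian of type} $(A,\beta,\theta)$ if
\begin{equation}\label{sigma}
\sigma_i\longmapsto\frac{\theta}{p}\sum_{a\in A}u_i(a)
\end{equation}
defines homomorphisms $\C B_n\to E_n$ with $\dim f(V^{\otimes n})=p^n\dim(fE_n)/\dim E_n$ for all $f\in\C B_n$. It is \emph{unitary of type} $(p,t,\theta)$ if moreover
\[A=\F,\qquad \beta(a,a')=\psi(\Tr(\gamma a\bar a')),\qquad t=-\bar\gamma/\gamma\ne1 .\]
\end{definition}

In the unitary case $t^{p+1}=1$. Rescaling and conjugating $A$ shows that $\beta$ depends, up to isomorphism, only on $\{t,t^{-1}\}$.

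\begin{lemma}\label{gauss}
Let $F:\mathcal C\to\mathcal D$ be a central tensor functor between integral fusion categories. Suppose that $U=F(V)$ is simple of dimension $p$, and that $U\otimes U^*=\bigoplus_{a\in A}a$ for an abelian group $A$ of invertible objects. Then $V$ is Gaussian of some type $(A,\beta,\theta)$, where $\theta$ is the twist of $V$, and $\End(U^{\otimes n})=E_n$.
\end{lemma}

\begin{proof}
Choose isomorphisms $\ell_a:a\otimes U\to U$. Define $\varphi_i(a):a\otimes U^{\otimes n}\to U^{\otimes n}$ by moving $a$ past $i-1$ factors with $c_a^{-1}$ and then applying $\ell_a$. The formula
\[T_a(f)=\varphi_1(a)(1_a\otimes f)\varphi_2(a)^{-1}\]
does not depend on the choice of $\ell_a$, and defines an action of $A$ on $\End(U\otimes U)$. Put
\[u(a)=T_a(1)=(\ell_ac_a\otimes1)(1\otimes\ell_a^{-1}).\]
These elements span the $p^2$ one-dimensional summands of $\Hom(U^*\otimes U,U\otimes U^*)\cong\End(U\otimes U)$, so they form a basis. Naturality of $c_Y$ with respect to $\ell_a$ says that $T_a(\sigma_1)=\sigma_1$. Hence $\sigma_1$ is a multiple of $\sum_a u(a)$.

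Identify $a\otimes a'$ with $a'\otimes a$. Then $\varphi_i(a)$ and $\varphi_j(a')$ commute up to a scalar. For $i=j$ this is Schur's lemma. For $(i,j)=(2,1)$, both composites have the form $(1\otimes\ell_a)(g\otimes1)$ with $g:a\otimes a'\otimes U\to U\otimes a$ an isomorphism of simple objects. So conjugation by $\varphi_2(a)$ multiplies $u(a')$ by a scalar $\beta(a,a')^{-1}$, and $\beta$ is a bicharacter.

Let $u_i(a)$ be $u(a)$ acting on the factors $i,i+1$. The identity $T_a(u(a'))=u(a+a')$ gives the first relation in \eqref{rel}. It also shows that conjugation by $\varphi_1(a)$ multiplies $u(a')$ by $\beta(a',a)^{-1}$. On three factors, conjugation by $\varphi_2(a)$ therefore multiplies $u_2(a')$ by $\beta(a',a)^{-1}$, while $\varphi_1(a)$ commutes with $u_2(a')$. This gives the second relation. If $\beta(a,-)=1$, then $u(a)\sigma_1=\sigma_1$ and $a=0$. Thus $\beta$ is nondegenerate.

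We use the spherical structure with positive dimensions. For $a\ne0$ the right partial trace of $u(a)$ vanishes, because $\Hom(\mathbf 1,a)=0$. So all nontrivial monomials in $E_n$ have trace zero. This gives the scalar in \eqref{sigma}, the formula for dimensions of images, and an embedding $E_n\subset\End(U^{\otimes n})$. Both algebras have dimension $p^{2n-2}$.
\end{proof}

\begin{proposition}\label{three}
A simple object $V$ of dimension $p$ in a weakly group-theoretical braided fusion category is equivalent to one of the following:
\begin{itemize}
\item[(i)] a braided vector space of diagonal type;
\item[(ii)] a $p$-dimensional object of the center $\mathcal Z(\Vect_\Gamma^\omega)$ supported on the class of $x$, where $\Gamma=\Z_p\rtimes\langle x\rangle$ is finite and $x$ acts by $1\neq t\in\F_p^\times$;
\item[(iii)] a unitary object, with $\theta$ a root of unity.
\end{itemize}
\end{proposition}

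\begin{proof}
The subcategory generated by $V$ is integral and weakly group-theoretical. De-equivariantize it as in Lemma \ref{core}. Since $p$ is prime, $F(V)$ is either a sum of invertible objects or simple.

\emph{Case 1: $F(V)$ is a sum of invertible objects.} They generate a category $\Vect_\Gamma^\omega$, and $F(V)$ is an object of its center. The group $G$ acts on $\Gamma$ by automorphisms and is transitive on the support $X$ of $F(V)$. Hence the conjugacy classes in $X$ all have size $1$, or $X$ is one class of size $p$.

In the first situation $\Gamma$ is abelian, and either it is cyclic or the homogeneous components are one-dimensional. So $F(V)$ is a sum of invertible objects of the center. This gives (i), since every quadratic form on a free abelian group comes from a bicharacter. In the second situation $X\cong\Aff(p,t)$ by \cite{EGS}. Its enveloping group is $\Z_p\rtimes_t\Z$, see \cite[\S2]{AHV}. Inflating to a suitable finite quotient of this group does not change the braid group representations, and gives (ii).

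\emph{Case 2: $U=F(V)$ is simple.} Then $U\otimes U^*$ lies in the pointed neutral component, so Lemma \ref{gauss} applies. The group $A$ is $G$-stable. If it were cyclic, $pA$ would span a $G$-stable Tannakian subcategory. Hence $A=\F_p^2$ and $\beta=\psi\circ b$ for a nondegenerate bilinear form $b$.

If $b(a,a)\ne0$ for all $a\ne0$, the symmetric part of $b$ is a norm form on $\F$. The alternating part is unique up to a scalar. So $b(a,a')=\Tr(\gamma a\bar a')$ with $\Tr\gamma\ne0$, and we are in (iii).

Otherwise choose a basis $a,a'$ with $b(a,a)=0$, and put $\lambda=b(a,a')$, $\mu=b(a',a)$, $\nu=b(a',a')$. Then $\lambda\mu\ne0$. On $\C^p$ let $\mathsf Xv_j=v_{j+1}$ and $\mathsf Zv_j=\zeta^jv_j$. The assignment
\[u_i(a)\mapsto \mathsf Z_i\mathsf Z_{i+1}^{-1},\qquad
u_i(a')\mapsto \mathsf X_i^{-\mu}\mathsf X_{i+1}^{-\lambda}\mathsf Z_i^{\nu/\lambda}\]
respects \eqref{rel}, and nontrivial monomials have trace zero. Summing \eqref{sigma} first over the multiples of $a$, we find that $\sigma_1$ sends $v_i\otimes v_j$ to a root of unity times $v_j\otimes v_{ti+(1-t)j}$, where $t=-\lambda/\mu$. After reversing the order of the factors, this is (i) if $t=1$ and (ii) with $\omega=1$ otherwise.
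\end{proof}

Next we resolve the cocycle in case (ii).

\begin{lemma}\label{resolve}
In Proposition \ref{three}(ii) we may take $\omega=1$ if $t\ne-1$. If $t=-1$, we may take $\omega$ inflated from the dihedral group of order $2p$, with $\omega^p=1$.
\end{lemma}

\begin{proof}
The element $x$ acts on $H^1(\Z_p,\C^\times)$ and $H^3(\Z_p,\C^\times)$ by $t^{-1}$ and $t^{-2}$, and $H^2(\Z_p,\C^\times)=0$. Since $t\ne1$, the Hochschild--Serre spectral sequence gives
\[H^3(\Gamma,\C^\times)=H^3(\langle x\rangle,\C^\times)\oplus H^3(\Z_p,\C^\times)^x .\]
Let $N=\ord x$. The first summand vanishes after pull-back along $\Z_{N^2}\to\Z_N$, see \cite[\S5.2]{HLY}. The second is zero unless $t=-1$, and then it comes from the dihedral group. So it suffices to inflate to $\Z_p\rtimes\Z_{N^2}$.
\end{proof}

\section{Construction of unitary objects}

\subsection{Burau and Weil representations}
Fix a unitary type $(p,t,\theta)$. Let $M_n=\F^{n-1}$ have basis $e_1,\dots,e_{n-1}$. Let $h$ be the sesquilinear form, linear in the first variable, with
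\[h(e_i,e_i)=1+t,\qquad h(e_{i+1},e_i)=-1,\qquad h(e_i,e_{i+1})=-t,\]
and all other values zero. Its determinant is $1+t+\dots+t^{n-1}$, and $\gamma h$ is skew-Hermitian. Put $\langle m,m'\rangle=\Tr(\gamma h(m,m'))$. By \eqref{rel}, $E_n$ has a basis $[m]$, $m\in M_n$, with
\[[m][m']=\psi(\langle m,m'\rangle/2)[m+m'],\qquad u_i(a)=\psi(-\Tr(\gamma a\bar a)/2)\,[ae_i].\]
Comparing coefficients of $[m+ae_i]$ gives
\begin{equation}\label{burau}
\sigma_i[m]=[r_im]\sigma_i,\qquad r_im=m-h(m,e_i)e_i .
\end{equation}
The $r_i$ are the reduced Burau matrices at $t$.

Let $M$ be a nondegenerate skew-Hermitian space of dimension $d$ over $\F$. By \cite{Ge}, the simple module of its twisted group algebra carries the Weil representation $\mathcal W$ of the unitary group. It implements $[m]\mapsto[gm]$ and has character
\begin{equation}\label{weil}
\operatorname{tr}\mathcal W(g)=(-1)^d(-p)^{\dim\ker(g-1)} .
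\end{equation}

\begin{lemma}\label{modules}
If $t^n\ne1$, then $E_n$ has one simple module, and $-\sigma_i=\theta\,\mathcal W(r_i)$ on it. If $t^n=1$ and $n\geq3$, then $E_n$ has $p^2$ simple modules, indexed by the characters of the radical of $M_n$. On the \emph{neutral} one, which has trivial character, $-\sigma_i=\theta\,\mathcal W(r_i)$ for the Weil representation of $M_n/\mathrm{rad}\cong M_{n-1}$.
\end{lemma}

\begin{proof}
The radical is zero if $t^n\neq1$, and a line complementary to $M_{n-1}$ otherwise. By \eqref{burau}, $\sigma_i$ and $\mathcal W(r_i)$ are proportional. Their normalized traces are $\theta/p$ and $-1/p$.
\end{proof}

We shall need the eigenvalues of $-\theta^{-1}\sigma_1$. If $t\ne-1$, then \eqref{weil} with $d=1$ shows that, on the simple $E_2$-module, they are the values at $-t$ of the nontrivial characters of $\mu_{p+1}\subset\F^\times$. If $t=-1$, then $E_2$ is commutative. Evaluating the Gauss sum gives the eigenvalue $1$ once, and every other $p$-th root of unity $p+1$ times.

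\subsection{The exceptional types}
We call $(p,t,\theta)$ \emph{exceptional} if $p$ and $\ord t$ occur in the following table, $\theta^k=1$ and $\theta\ne1$.
\begin{equation}\label{table}
\begin{array}{c|c|c|c|c|c}
p&\ord t&k&n_0&\text{series}&\text{value at }s=1\\\hline
3&2&3&6&(2)_s(3)_s(6)_s&36\\
3&4&4&4&(3)_s(4)_s^2&48\\
5&6&3&6&(5)_s(6)_s^4&6480
\end{array}
\end{equation}
Up to $t\mapsto t^{-1}$ there are $2+3+2$ exceptional types.

\begin{proposition}\label{exist}
Every exceptional type is realized in an integral weakly group-theoretical braided fusion category. Those in the first row are realized by Yetter--Drinfeld modules over a semisimple Hopf algebra.
\end{proposition}

\begin{proof}
Tensoring with an invertible object of a pointed braided category changes $\theta$ by any root of unity. So we need only realize $p$ and $t$.

Let $\langle t\rangle$ act on the pointed braided category of $\F$ with quadratic form $Q(a)=\psi(a\bar a)$. A braided crossed extension exists by \cite{ENO2}, since $H^3(\langle t\rangle,\F)$ and $H^4(\langle t\rangle,\C^\times)$ vanish. Each nontrivial component has one simple object, of dimension $p$. The object $U$ of degree $t$ has an equivariant structure because the group is cyclic. It is Gaussian by Lemma \ref{gauss}, and the least $n$ for which $E_n$ is not simple is $\ord t$.

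If $\beta$ has an isotropic vector, this least $n$ is at most $p$. Indeed, the commutator form then degenerates when $1+t'+\dots+t'^{\,n-1}=0$, where $t'=-\lambda/\mu\in\F_p$ is as in the proof of Proposition \ref{three}. This settles the last two rows. In the first row $E_2$ is commutative, so $\beta$ is symmetric. The eigenvalues of $\sigma_1^2$ are proportional to the values of $Q$, and have multiplicities $1,4,4$. A hyperbolic $\beta$ would give $5,2,2$. So the object is unitary with $t=-1$.

For the last assertion let $\mathcal T$ be the Tambara--Yamagami category, with positive sign, of $A=\F_3^2$ and $\chi(a,a')=\psi(a_1a_2'+a_2a_1')$. It has a fiber functor, and the swap $\iota$ of the coordinates acts on it. The equivariantization is $\Rep H$ for a semisimple Hopf algebra $H$ of dimension $36$, and is Morita equivalent to $\mathcal T\rtimes\Z_2$ \cite{Ni}. By \cite{GNN}, its center is the equivariantization of a braided $\Z_2^2$-crossed extension of $\mathcal Z(\Vect_A)$.

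Identify $\hat A$ with $A$ by $\chi$, and let $g\in\Z_2^2$ be the product of the duality and $\iota$. The $(-1)$-eigenspace of $g$ on $A\oplus\hat A$ is a graph of $\pm\iota$. Its quadratic form $\psi(\pm(a_1^2+a_2^2))$ is anisotropic. The component of degree $g$ has nine simple objects, each of dimension $3$, so $\Z_2^2$ fixes one of them, say $U$. The equivariant objects over $U$ are the modules over a twisted group algebra of $\Z_2^2$. In this algebra $g$ is central, since it acts by a multiple of the twist. The algebra is therefore commutative, and $U$ has an equivariant structure. Now $U\otimes U$ is the sum of a coset of the $(-1)$-eigenspace, and the preceding paragraph applies.
\end{proof}

\begin{lemma}\label{charged}
For an exceptional type, the full twist of $B_{n_0}$ acts by $1$ on the neutral module, and by a scalar different from $1$ on every other simple $E_{n_0}$-module.
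\end{lemma}

\begin{proof}
The Burau matrix of the full twist is $t^{n_0}=1$, and $\theta^{n_0(n_0-1)}=1$. This gives the first claim. In the first model above, $U^{\otimes n_0}$ is a multiple of $\bigoplus_{a\in\F}a$, and the full twist acts on the summand $a$ by a fixed multiple of $Q(a)$. Exactly one of its values is taken on a single module. The automorphism $[m]\mapsto[-m]$ fixes all $\sigma_i$, so it fixes this module. Hence this module is the neutral one.
\end{proof}

\section{Reduction modulo $p$}

\subsection{The special fibre}
Let $t\ne1$ and $q$ lie in $\kk^\times$. Let $D=\kk[z]/(z^p)\rtimes\kk\langle x\rangle$, where $z$ is primitive, $x$ is group-like of suitable finite order, and $xzx^{-1}=tz$. Let $L=L(t,q)=\kk[z]/(z^p)\,y$ be the Yetter--Drinfeld module over $D$ with
\[xy=qy,\qquad \delta(f(z)y)=f\bigl((1-t)z\otimes1+1\otimes z\bigr)(x\otimes y).\]
Then $L^{\otimes n}=\kk[z_1,\dots,z_n]/(z_1^p,\dots,z_n^p)$, and $\sigma_i$ acts as $q$ times the substitution
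\begin{equation}\label{subst}
z_i\mapsto(1-t)z_i+z_{i+1},\qquad z_{i+1}\mapsto tz_i .
\end{equation}
Put $K=\B(L)$. By \cite[\S13.2]{HS}, $K\#\kk[z]/(z^p)$ is the Nichols algebra on $z,y$ with diagram $(1,t,q)$. We write its roots as $ny+jz$. The roots with $n=1$ are $y+jz$ for $0\le j<p$, with labels $qt^j$. The next lemma can also be extracted from the classification in \cite{HW}.

\begin{lemma}\label{count}
Suppose that $K$ is finite. If $t=-1$, then $p=3$ and $q=-1$. If $t\ne-1$, then $q(-t)^j=-1$ for at least $(p-1)/2$ values $j\in\{0,\dots,p-1\}$.
\end{lemma}

\begin{proof}
A root $2y+jz$ has $j$ odd and $j\le2p-2$. So (D1) gives $\dim K_2\le p(p+1)/2+p-1$, that is,
\[\dim\ker(1+\sigma_1)\ge(p-1)(p-2)/2 .\]
The substitution \eqref{subst} has eigenvalues $1$ and $-t$. If $t\ne-1$, then $\sigma_1$ is diagonalizable, and each $j$ contributes the eigenvalue $q(-t)^j$ with multiplicity $p$. This gives the claim. If $t=-1$, the only eigenvalue is $q$, so $q=-1$. Both reflections preserve the diagram $(1,-1,-1)$, whose Cartan matrix has off-diagonal entries $1-p$ and $-1$. It must be of finite type, so $p=3$.
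\end{proof}

Now assume that $t^{p+1}=1$. If $t\ne-1$, the order of $-t$ is at least $3$ and divides $p+1$. Lemma \ref{count} then leaves only $p=3$, $\ord t=4$, $q\in\{t^{-1},-1,1\}$, and $p=5$, $\ord t=6$, $q\in\{-1,t^{-1}\}$. We call these pairs $(t,q)$, together with $p=3$, $t=q=-1$, \emph{admissible}.

Successive reflections give the following positive roots other than $z$.
\[
\begin{array}{c|c|c|l|l}
p&\ord t&q&\text{roots}&\text{heights}\\\hline
3&2&-1&y,\ y+z,\ y+2z&2,3,2\\
3&4&t^{-1}&y,\ y+z,\ y+2z&4,3,4\\
3&4&-1&y,\ y+z,\ 2y+3z,\ y+2z&2,4,2,3\\
5&6&-1&y,\ y+z,\ y+2z,\ 2y+5z,\ 3y+8z,\ y+3z,\ y+4z&2,3,6,3,2,5,6
\end{array}
\]
The two remaining pairs arise from the last two rows by the reflection at $z$. It replaces $(t,q)$ by $(t^{-1},qt^{p-1})$ and preserves heights and degrees in $y$. From (D1) and (D2) we obtain the following.

\begin{lemma}\label{K}
Let $(t,q)$ be admissible. For $\ord t=2,4,6$ respectively, $K$ has Hilbert series $(2)_s^2(3)_s$, $(3)_s(4)_s^2$, $(5)_s(6)_s^4$, and is defined by relations of degree at most $3$, $4$, $6$.
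\end{lemma}

\begin{lemma}\label{missing}
Let $(t,q)$ be admissible and let $R$ be a finite pre-Nichols algebra of $L$ over $D$. If $t\ne-1$, then $R_2=K_2$. If $t=-1$, then $R$ has two linearly independent quadratic relations on which $x$ acts by $-1$.
\end{lemma}

\begin{proof}
Let $W$ be a composition factor of the kernel of $R_2\to K_2$. It is generated by a vector $w$ with $\delta(w)=x^2\otimes w$ and $xw=\eta_0w$, where $\eta_0\in\langle t\rangle$. The algebra $\B(L\oplus W)\#\kk[z]/(z^p)$ is a finite Nichols algebra of diagonal type on $z,y,w$. Its roots include $w+jz$ for $0\le j<p$ if $t\ne-1$, and $w$ if $t=-1$. By (D3), applied to $y+iz$ and $w+jz$, the diagram
\[(\lambda,\ \lambda^2\eta,\ \eta^2),\qquad \lambda=qt^i,\quad \eta=\eta_0t^j,\]
has a finite Nichols algebra. The value $\lambda=1$ occurs for every admissible pair.

If $p=5$, we can choose $\eta$ of order $3$, and $(1,\eta,\eta^2)$ contradicts Lemma \ref{count}. If $p=3$ and $\eta=-1$ occurs, then $(1,-1,1)$ contradicts it. If $\ord t=4$ and $\eta=-1$ does not occur, we can take $\eta=1$ and $\lambda$ of order $4$, and $(\lambda,-1,1)$ contradicts it. So there is no $W$ when $t\ne-1$.

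When $t=-1$, $W$ is one-dimensional, and we have shown that $x$ acts trivially on it. The kernel of $1+\sigma_1$ contains $z_1+z_2$ and $(z_1+z_2)^2z_1$, on which $x$ acts by $-1$. These elements must vanish in $R$.
\end{proof}

\subsection{Degeneration of unitary objects}

\begin{proposition}\label{reduce}
Let $V$ be unitary of type $(p,t,\theta)$ with $\theta$ a root of unity. For some $q$, there is a pre-Nichols algebra $R$ of $L(t,q)$ over $D$ with Hilbert series $H_V$. The eigenvalues of $\sigma_1$ on $L\otimes L$ are the reductions of its eigenvalues on the regular $E_2$-module.
\end{proposition}

\begin{proof}
\emph{Step 1: an order in $E_n$.} Let $\varpi^2=\zeta-1$. Let $\mathcal O$ be the local ring of $\mathbb Q(\theta,\varpi)$ at a prime over $p$, with residue field embedded in $\kk$. Let $\mathcal E_n$ be the $\mathcal O$-algebra generated by the elements $X_m=([m]-1)/\varpi$. Substitute $[m]=1+\varpi X_m$ in the multiplication rule and in $[m]^p=1$, and recall that $p$ is a unit times $\varpi^{2p-2}$. We find that the ordered monomials with exponents less than $p$, in the $X_m$ for an $\F_p$-basis of $M_n$, form an $\mathcal O$-basis of $\mathcal E_n$. Modulo $\varpi$ we get
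\[X_{m+m'}\equiv X_m+X_{m'},\qquad X_mX_{m'}-X_{m'}X_m\equiv\langle m,m'\rangle,\qquad X_m^p\equiv0 .\]
So $\bar{\mathcal E}_n=\mathcal E_n\otimes\kk$ is the restricted Weyl algebra of $M_n\otimes_{\F_p}\kk$.

If $t^n\ne1$, then $\mathcal E_n$ is an Azumaya algebra, and $\sigma_i$ normalizes it by \eqref{burau}. So $\sigma_i$ is a scalar times a unit of $\mathcal E_n$. Having finite order, it is itself a unit. By the monomial basis, $\sigma_i\in\mathcal E_n$ for all $n>i$.

\emph{Step 2: comparison with $L$.} The algebra $\End_\kk(L^{\otimes n})$ is the restricted Weyl algebra on the $z_i$ and $\partial_i$. The formula
\[X_{ae_i}\longmapsto a\,t^{-i}(tz_i-z_{i+1})-\gamma\bar a\,t^{i}(\partial_i-\partial_{i+1})\]
respects commutators. It embeds $\bar{\mathcal E}_n$ as a subalgebra over which $\End_\kk(L^{\otimes n})$ is free, and it carries $r_i$ to conjugation by \eqref{subst}. The image and the substitutions commute with $\sum z_i$ and $\sum t^i\partial_i$. If $t^n\ne1$, these two elements and the image generate $\End_\kk(L^{\otimes n})$. Hence $\sigma_i$ reduces to a scalar times \eqref{subst}. By the braid relations this scalar $q$ is independent of $i$. The same then holds for all $n$. The claim on eigenvalues follows from freeness.

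\emph{Step 3: the algebra $R$.} Let $J_n=\{f\in\mathcal E_n: S_nf=0\}$. It is a right ideal and a direct summand over $\mathcal O$. It is stable under $[m]\mapsto[tm]$, which fixes all $\sigma_i$. Put $I_n=\bar J_nL^{\otimes n}$. This space is stable under $x$, $\sum z_i$ and $\sum t^i\partial_i$, so it is a Yetter--Drinfeld submodule. By freeness,
\[\dim L^{\otimes n}/I_n=p^n\dim(\bar{\mathcal E}_n/\bar J_n)/\dim\bar{\mathcal E}_n=\dim\B(V)_n .\]

For $n=i+j$, the algebra $\mathcal E_n$ is free over $\mathcal E_i\otimes\mathcal E_j$. So the kernel of left multiplication by $S_i\otimes S_j$ is $(J_i\otimes1)\mathcal E_n+(1\otimes J_j)\mathcal E_n$. Shifting indices changes the embedding of Step 2 by a power of $[m]\mapsto[tm]$. Hence the reduction of this kernel, applied to $L^{\otimes n}$, gives $I_i\otimes L^{\otimes j}+L^{\otimes i}\otimes I_j$. Now $S_n$ is a left multiple of $S_i\otimes S_j$, and also $S_n=(S_i\otimes S_j)\Delta_{i,j}$, where $\Delta_{i,j}\in\Z B_n$ is the component of the coproduct. The first fact shows that $I=\bigoplus I_n$ is an ideal, and the second that it is a coideal. Take $R=T(L)/I$.
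\end{proof}

\begin{corollary}\label{necessary}
If $V$ is as in Proposition \ref{reduce} and $\B(V)$ is finite, then the type of $V$ is exceptional.
\end{corollary}

\begin{proof}
The algebras $R$ and $K$ are finite, so $(t,q)$ is admissible. If $t\ne-1$, Lemmas \ref{count} and \ref{missing} show that $\sigma_1$ has the eigenvalue $-1$ at least $(p-1)/2$ times on the simple $E_2$-module. If $t=-1$, it has this eigenvalue at least twice on $E_2$. By the description of the eigenvalues after Lemma \ref{modules}, $\theta^k=1$ and $\theta\ne1$.
\end{proof}

\section{The exceptional Nichols algebras}

In this section $V$ has exceptional type, and $k,n_0$ are as in \eqref{table}. Write $1/H_V(s)=\sum c_ns^n$.

\subsection{Low degrees}
We use two geometric results. Regard $V^{\otimes n}$, with $\sigma_i$ acting by minus the braiding, as a local system on the complement of the discriminant in $\Sym^n\C$. Kapranov and Schechtman \cite[\S3.3]{KS} proved that
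\begin{equation}\label{ks}
\operatorname{Tor}^{\B(V)}_{i,n}(\mathbf 1,\mathbf 1)\cong IH^{n-i}(\Sym^n\C,V^{\otimes n}).
\end{equation}
Here $n$ is the internal degree, and intersection cohomology is indexed from $0$.

Let $\tau$ be a primitive complex $n_0$-th root of unity. For $n<n_0$, the reduced Burau representation at $\tau$ has finite image $G_{(n)}\subset\mathrm{GL}_{n-1}(\Z[\tau])$. In the notation of Shephard and Todd these groups are
\[\Z_3,\ G_4,\ G_{25},\ G_{32}\quad(k=3),\qquad\qquad \Z_4,\ G_8\quad(k=4).\]
Put $G=G_{(n_0-1)}$, and let $\mathfrak h$ be its reflection representation, of dimension $d=n_0-2$. Let $\Sym_0^n$ be the space of configurations with sum zero. The second result is the elliptic and parabolic case of Deligne--Mostow theory, with all weights equal to $1/n_0$, see \cite[\S3]{Lo} and \cite{DM,CHL}.
\begin{itemize}
\item For $n<n_0$ we have $\Sym_0^n\cong\C^{n-1}/G_{(n)}$, compatibly with monodromy.
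\item The weighted projective space $P=(\Sym_0^{n_0}\setminus0)/\C^\times$ is the quotient of $\mathfrak h$ by a crystallographic group. The linear part of the monodromy is the Burau representation modulo its invariant line, and has image $G$. Thus $P=\mathcal A/G$ for an abelian variety $\mathcal A$ with $H^1(\mathcal A,\C)=\mathfrak h\oplus\bar{\mathfrak h}$.
\end{itemize}

In each row of \eqref{table} there is a ring homomorphism $\Z[\tau]\to\F$ with $\tau\mapsto t$. Since $\theta^k=1$, the rule $\sigma_i\mapsto\theta$ defines a nontrivial power $\epsilon$ of the determinant of $G_{(n)}$. When $t^n\neq1$, let $\chi$ be the character of $\mathcal W$ pulled back to $G_{(n)}$. Finally let $\Phi$ be the virtual character
\[\Phi=\Lambda^d(\mathfrak h\oplus\bar{\mathfrak h})-\Lambda^{d-1}(\mathfrak h\oplus\bar{\mathfrak h}).\]

\begin{lemma}\label{coeff}
If $n<n_0$ and $t^n\ne1$, then $c_n=(-1)^np\,\langle\epsilon\chi,1\rangle_{G_{(n)}}$. Moreover, $c_{n_0}=\langle\epsilon\chi\Phi,1\rangle_G$.
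\end{lemma}

\begin{proof}
The bar complex gives $c_n=\sum_i(-1)^i\dim\operatorname{Tor}_{i,n}$. We compute \eqref{ks} one simple $E_n$-module $W$ at a time. The multiplicity of $W$ in $V^{\otimes n}$ has dimension $p$ if $t^n\ne1$, and $1$ if $t^n=1$.

For $n<n_0$ and $t^n\ne1$, the local system $W$ has character $\epsilon\chi$ by Lemma \ref{modules}. Its intersection cohomology on $\C\times\C^{n-1}/G_{(n)}$ is the space of invariants, in degree $0$. This gives the first formula.

For $n=n_0$, the intersection cohomology is the stalk at the vertex of the cone $\Sym_0^n$. The full twist is the monodromy along the $\C^\times$-orbits. By Lemma \ref{charged}, only the neutral module $W$ contributes. It has character $\epsilon\chi$ and descends to $P$, where
\[IH^j(P,W)=\bigl(\Lambda^j(\mathfrak h\oplus\bar{\mathfrak h})\otimes W\bigr)^G .\]
Let $b_j$ be the dimension of this space. By the Gysin sequence and the hard Lefschetz theorem on $\mathcal A$, the stalk has dimension $b_j-b_{j-2}$ in degrees $j\le d$, and it vanishes above $d$. As $d$ and $n_0$ are even, $c_{n_0}=b_d-b_{d-1}$.
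\end{proof}

\subsection{The Hilbert series}

\begin{proposition}\label{series1}
In the last two rows of \eqref{table}, $H_V$ is the series listed there.
\end{proposition}

\begin{proof}
Here $d=p-1$. For $p$-regular elements, the kernel in \eqref{weil} has the same dimension as the complex fixed space. Among the groups $G_{(n)}$, only $G$ has order divisible by $p$. Its elements of order $p$ form one class, and have each primitive $p$-th root of unity as an eigenvalue once. The centralizer of such an element $g$ is generated by $g$ and the scalars, and has order $p(p+1)$. The lattice has rank one over $\Z[\tau,\zeta]$, so $g-1$ has a one-dimensional kernel modulo $p$. Thus $\chi(g)=-p$, although $g$ has no complex fixed vector. The other scalar multiples of $g$ have no fixed vector in either characteristic.

For a reflection group $G'$, M\"obius inversion over its flats $X$ gives
\begin{equation}\label{mobius}
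\frac1{|G'|}\sum_{g\in G'}(-p)^{\dim\operatorname{Fix}g}f(g)=\sum_X\frac{\pi_X(-p)\,|G'_X|}{|G'|}\,\langle f,1\rangle_{G'_X}.
\end{equation}
Here $f$ is a class function, $G'_X$ is the pointwise stabilizer of $X$, and $\pi_X$ is the characteristic polynomial of the arrangement restricted to $X$. The following data are taken from \cite[Appendix C]{OT}. The last column is the sum of the coefficients in \eqref{mobius}.
\[
\begin{array}{c|c|l|l|c}
&\dim X&\text{flats and stabilizers}&\text{roots of }\pi_X&\\\hline
G_8&2&1\ (1)&1,5&1/3\\
\text{order }96&1&6\ (\Z_4)&1&-1\\
&0&1\ (G_8)&&1\\\hline
G_{32}&4&1\ (1)&1,7,13,19&1/5\\
\text{order }155520&3&40\ (\Z_3)&1,7,13&-1\\
&2&240\ (\Z_3^2),\ 90\ (G_4)&1,7&2\\
&1&40\ (G_{25}),\ 360\ (G_4\times\Z_3)&1&-2\\
&0&1\ (G_{32})&&1
\end{array}
\]

First take $f=\epsilon$. Only the trivial stabilizer contributes. The groups $G_4$ and $G_{25}$ have orders $24$ and $648$, and their characteristic polynomials have roots $1,3$ and $1,4,7$. So $\langle\epsilon\chi,1\rangle$ equals $2,2,1$ for $\Z_3,G_4,G_{25}$, and $1$ for $\Z_4$. For $G$ the class of order $p$ adds $-(p+1)/(p(p+1))=-1/p$, and the result is $0$.

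Next take $f=\epsilon\Phi$. Let $\mathfrak a$ be the reflection representation, of dimension $r$, of an irreducible factor of $G_X$. Its exterior powers are irreducible by Steinberg's theorem, and a generating reflection has only the eigenvalues $1$ and $-\tau$ on them. Comparing eigenvalues shows that $\Lambda^i\mathfrak a\cong\Lambda^j\mathfrak a\otimes\det$ only for $(i,j)=(r,0)$. For $k=4$, there is no such isomorphism with $\det^2$ in place of $\det$. Put $m=\dim X$. If $\epsilon=\det^{\pm1}$, it follows that
\[\langle\epsilon\Phi,1\rangle_{G_X}=\binom{2m}{m}-\binom{2m}{m-1},\]
which is $1,1,2,5,14$ for $m=0,\dots,4$. If $k=4$ and $\epsilon=\det^2$, only the trivial stabilizer contributes. So \eqref{mobius} equals $2/3$ for $G_8$ in all cases, and $14/5-5+4-2+1=4/5$ for $G_{32}$.

An element $g$ of order $p$ has $\det(1+ug)=\bigl((1+u^p)/(1+u)\bigr)^2$ on $\mathfrak h\oplus\bar{\mathfrak h}$. Hence $\Phi(g)=2p-1$, and this class adds $-(2p-1)/p$. In both rows $c_{n_0}=-1$.

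By Lemma \ref{coeff}, $1/H_V$ is congruent to
\[1-3s+3s^2-s^4\pmod{s^5},\qquad 1-5s+10s^2-10s^3+5s^4-s^6\pmod{s^7}\]
in the two rows. These are the expansions of the inverses of $(3)_s(4)_s^2$ and $(5)_s(6)_s^4$. In Proposition \ref{reduce} the pair $(t,q)$ is admissible, by the statement on eigenvalues. By Lemma \ref{K}, the surjection $R\to K$ is bijective in degrees up to $n_0$, and $K$ has no defining relations of higher degree. So $R=K$.
\end{proof}

\begin{proposition}\label{series2}
In the first row of \eqref{table}, $H_V=(2)_s(3)_s(6)_s$.
\end{proposition}

\begin{proof}
Let $R$ be as in Proposition \ref{reduce}. Here $q=-1$ and $c_2=4$. On $G_4=\mathrm{SL}_2(3)$ the character $\chi$ is $9$ at the identity, $-3$ on the eight elements of order $3$, and $1$ elsewhere. So $\langle\epsilon\chi,1\rangle=1$ and $c_3=-3$. Thus $\dim R_2=5$ and $\dim R_3=6$, while $\dim K_2=4$ and $\dim K_3=3$.

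Let $r$ span the kernel of $R_2\to K_2$. It is primitive with trivial self-braiding, so $r^2\ne0$. As $R$ is free over the Hopf subalgebra $\kk[r]$, the spaces $rL$ and $Lr$ have dimension $3$. Both therefore equal the kernel of $R_3\to K_3$. By Lemma \ref{K}, $R/rR=K$. Hence $H_V$ is $(2)_s^2(3)_s$ times the Hilbert series of $\kk[r]$. If $r^3=0$, this is the asserted series and $c_6=2$. If $r^3\ne0$, then $c_6=1$. It remains to show that $c_6$ is even.

We have $G_{32}=\Z_3\times\mathrm{Sp}_4(3)$, and we denote irreducible representations of $\mathrm{Sp}_4(3)$ by their degrees \cite{Atlas}. The norm form of $\F_9$ is $a_1^2+a_2^2$. So $\mathcal W$ restricts to the tensor square of a Weil representation $\mathbf4\oplus\mathbf5$ of $\mathrm{Sp}_4(3)$. The part on which $-1$ acts nontrivially is twice $\mathbf4\otimes\mathbf5$. Hence $\Lambda^3$ contributes an even number to $\langle\epsilon\chi\Phi,1\rangle$.

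The other part is
\[\mathbf4\otimes\mathbf4\ \oplus\ \mathbf5\otimes\mathbf5=\mathbf6\oplus\mathbf{10}\oplus\overline{\mathbf{10}}\oplus\mathbf{15};\]
the two constituents of degree $10$ are conjugate because $\chi$ is real. The character $\epsilon$ is nontrivial on $\Z_3$. Up to conjugation, it selects from $\Lambda^4(\mathfrak h\oplus\bar{\mathfrak h})$ the summand
\[\Lambda^4\mathfrak h\ \oplus\ \mathfrak h\otimes\Lambda^3\bar{\mathfrak h}=\mathbf1\oplus\mathbf6\oplus\mathbf{10}.\]
So $\Lambda^4$ contributes $2$, and $c_6$ is even.
\end{proof}

\section{Finite Nichols algebras of objects of odd prime dimension}

One case is left, the dihedral cocycle of Lemma \ref{resolve}.

\begin{proposition}\label{dihedral}
Let $V$ and $\omega$ be as in Lemma \ref{resolve} with $t=-1$. If $\B(V)$ is finite, then $\omega$ is a coboundary.
\end{proposition}

\begin{proof}
The structure constants of $V$ are roots of unity, so $V$ is defined over the local ring of a number field at a prime over $p$. The images of the symmetrizers are free over this ring. Their reductions form a pre-Nichols algebra with Hilbert series $H_V$. As $\omega$ reduces to $1$, the reduction $\bar V$ is an ordinary Yetter--Drinfeld module. Following \cite{HMV}, filter by the powers of the augmentation ideal of $\kk\Z_p$. The associated graded objects of $\kk\Gamma$ and $\bar V$ are $D$ and $L(-1,q)$. By Lemmas \ref{count} and \ref{missing}, $p=3$, $q=-1$, and the reduced algebra has two independent quadratic relations on which $x$ acts by $-1$.

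The kernel of $1+\sigma_1$ on $\bar V\otimes\bar V$ is spanned by the three squares and by two elements whose degrees lie over the two $3$-cycles of $S_3$. On each of these two spans, the $(-1)$-eigenspace of $x$ is a line. So in characteristic zero, $\sigma_1$ has the eigenvalue $-1$ both on the squares and in a degree over a $3$-cycle $g$.

The first fact means that $V$ has twist $-1$, so $x^2$ acts trivially and $V$ descends to $S_3$. The second means that the twist has the eigenvalue $1$ on $(V\otimes V)_g$. But its cube acts there by $\prod_{j=0}^2\omega(g,g^j,g)^{\pm1}$, and this number detects the class of $\omega$ on $\Z_3$. Hence this class is trivial, and so is the class of $\omega$.
\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $V$ be a simple object of odd prime dimension $p$ in a weakly group-theoretical braided fusion category. Then $\B(V)$ is finite if and only if $V$ is equivalent to one of the following:
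\begin{itemize}
\item[(i)] a braided vector space of diagonal type with finite dimensional Nichols algebra, as classified in \cite{H};
\item[(ii)] one of the five braided vector spaces of Theorem \ref{hmv};
\item[(iii)] a unitary object of one of the seven exceptional types.
\end{itemize}
All seven exceptional types occur, and their Hilbert series are given in \eqref{table}. In particular, for $p\ge11$ only diagonal type occurs.
\end{theorem}

\begin{proof}
Apply Proposition \ref{three}. Its case (ii) is settled by Lemma \ref{resolve}, Proposition \ref{dihedral} and Theorem \ref{hmv}. Its case (iii) is settled by Corollary \ref{necessary} and Propositions \ref{exist}, \ref{series1} and \ref{series2}.
\end{proof}

\begin{corollary}
No exceptional object is equivalent to an object of a category $\mathcal Z(\Vect_\Gamma^\omega)$. In particular, over some semisimple Hopf algebra there is a $3$-dimensional Yetter--Drinfeld module, with Nichols algebra of dimension $36$, that is not equivalent to any twisted or untwisted Yetter--Drinfeld module over a finite group.
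\end{corollary}

\begin{proof}
A nonzero object of $\mathcal Z(\Vect_\Gamma^\omega)$ contains a homogeneous vector $v$ which is an eigenvector of its own degree. Then $v^{\otimes n}$ spans a one-dimensional representation of $B_n$ for every $n$.

For an exceptional object, $V^{\otimes(n_0-1)}$ has no one-dimensional constituent. In the last two rows, we found $\langle\epsilon\chi,1\rangle_G=0$ for every nontrivial linear character $\epsilon$. For the trivial character, the coefficients in \eqref{mobius} add up to $1/p$, and the class of order $p$ adds $-1/p$. In the first row, the claim follows from the decomposition in the proof of Proposition \ref{series2}. So some element of $\C B_{n_0-1}$ annihilates $V^{\otimes(n_0-1)}$ but not $v^{\otimes(n_0-1)}$. The last assertion follows from Proposition \ref{exist}.
\end{proof}

\end{document}
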